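# The complexity of downward closures of higher-order pushdown languages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mandel, Mascle and Zetzsche recently proved that the downward closure of an indexed language has an NFA of triply exponential size, and that this is optimal. Indexed languages are those of order-2 pushdown automata. At higher orders, downward closures were known to be computable, but no complexity bound was available.

We determine the complexity at every order. For an order-$k$ pushdown automaton, we construct an NFA for the downward closure in $(2k-1)$-fold exponential time and a DFA in $2k$-fold exponential time. Both bounds are tight, and both extend to safe recursion schemes. Safety cannot be dropped: for unsafe schemes of order 6, the NFA size has no primitive-recursive bound.

## 1 Introduction

**Downward closures.** The downward closure $L{\downarrow}$ of a language $L$ consists of the words obtained from members of $L$ by deleting letters. It is regular for every $L$ [Hig52]. A verification algorithm can therefore exchange an infinite-state component for a finite automaton, at a cost that depends on the size of that automaton.

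**Higher-order pushdown automata.** An order-$k$ pushdown automaton ($k$-PDA) stores stacks nested to depth $k$. These automata correspond to the safe recursion schemes of order $k$ [DG86, KNU02]. Downward closures were shown to be computable for 2-PDA [Zet15], then for all $k$-PDA [HKO16], and then for unrestricted recursion schemes [CPSW16]. These algorithms enumerate candidate automata and give no size bound.

The optimal NFA size is exponential for $k=1$ [BLS15]. For $k=2$ it is triply exponential, by the theorem of Mandel, Mascle and Zetzsche [MMZ26]. For $k\ge3$, a $k$-fold exponential lower bound follows from [Zet16], and we know of no earlier upper bound.

**Contribution.** We show that the optimal size is $(2k-1)$-fold exponential for NFAs and $2k$-fold exponential for DFAs, for every $k\ge1$. Inclusion and equivalence of downward closures are $\mathsf{co}\text{-}(2k-1)\text{-}\mathsf{NEXP}$-complete. We also show that these bounds fail for unsafe recursion schemes, where order 6 already forces Ackermannian size.

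**Key ingredients.** We describe a $k$-PDA by a system of inequalities over functions of order $k-1$, and lower this order one step at a time. The necessary bookkeeping costs $k-1$ exponentials, which are paid only once. Each of the $k-1$ steps costs one more, as does the final conversion of a context-free grammar into an NFA.

From [MMZ26] we take two ideas. The first is to compare $u$ with $uzu$, where $u$ is a long product of factors with the same idempotent value. The second is to replace words by summaries whose length is bounded through a theorem of Jecker [Jec21].

The main new ingredient is a proof that passing from $u$ to $uzu$ loses no subwords at any order. The difficulty is that crossing $z$ leaves traces in the enclosing stacks, and later parts of the computation must cross those traces too. We handle this with a notion of simulation that survives each reduction of the order.

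**Structure of the paper.** Sections 2 and 3 give definitions and results. Section 4 translates automata into systems, and Section 5 assigns types to paths. Section 6 establishes the pumping property. Sections 7 and 8 use it to lower the order, and Section 9 proves the lower bounds. The proof of the simulation lemma is in Appendix A.

## 2 Preliminaries

**Higher-order pushdown automata.** A $0$-stack is a stack letter, and an $i$-stack is a nonempty sequence of $(i-1)$-stacks. The operation $\mathsf{rew}_\delta$ overwrites the top letter by $\delta$. The operations $\mathsf{push}_i$ and $\mathsf{pop}_i$ duplicate and remove the top $(i-1)$-stack. For $i<k$, the operation $\mathsf{pop}_i$ may not empty an $i$-stack.

A transition $(p,\gamma,a,\mathit{op},p')$ of a $k$-PDA applies in state $p$ with top letter $\gamma$. It reads $a\in\Sigma\cup\{\varepsilon\}$, performs $\mathit{op}$, and enters $p'$. A run starts with a single stack letter and accepts by emptying the $k$-stack in a designated state.

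**Recursion schemes.** A word recursion scheme is a nondeterministic, simply typed, call-by-name grammar with unary terminals and an end marker. Its order is the largest order of a nonterminal. It is *safe* if all types list their arguments by non-increasing order, and no argument subterm contains a parameter of smaller order than its own. A safe scheme of order $k$ can be turned into a $k$-PDA in polynomial time [KNU02, CS12].

**Semigroups.** Label the edges of a finite tree by elements of a finite semigroup $S$. We write $\nu\le\lambda$ if $\nu$ is an ancestor of $\lambda$ (possibly $\lambda$ itself), and $\mu(\nu,\lambda)$ for the product along the path between them. Suppose each node has a *rank*. Nodes $\nu\le\lambda$ of equal rank are *neighbours* if no node between them has larger rank. The connected components of this relation are the *classes*. We call the ranking a *split* if
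$$\mu(\nu,\lambda)\,\mu(\nu',\lambda')=\mu(\nu,\lambda)\tag{1}$$
whenever $\nu<\lambda$ and $\nu'<\lambda'$ lie in one class and on one branch. In particular, $\mu(\nu,\lambda)=\mu(\nu,\nu^+)$, where $\nu^+$ is the next node of the class towards $\lambda$.

**Theorem 2.1** (Colcombet [Col07]). *Every such tree has a split with ranks in $\{1,\dots,|S|\}$.*

For a finite monoid $M$, let $\mathsf{len}(M)$ be the largest $\ell$ such that $M$ has a submonoid isomorphic to $(\{1,\dots,\ell\},\max)$.

**Theorem 2.2** (Jecker [Jec21]). *Every word over $M$ of length $(\ell|M|^4)^{\mathsf{len}(M)}$ has $\ell$ consecutive nonempty factors that evaluate to the same idempotent. For the Boolean $d\times d$ matrices, $\mathsf{len}$ equals $(d^2+d+2)/2$.*

We write $a\le_{\mathcal J}b$ for $a\in MbM$, and use two standard facts about finite semigroups. If $a\in Mb$ and $b\le_{\mathcal J}a$, then $b\in Ma$. If $e$ is an idempotent in the minimal ideal of $S$, then $eSe$ is a group.

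**Complexity.** Let $\exp_0(n)=n$ and $\exp_{i+1}(n)=2^{\exp_i(n)}$. By *$i$-fold exponential* we mean $\exp_i(n^{O(1)})$. The order $k$ is always fixed.

## 3 Main results

**Non-deterministic automata.** Our main theorem is the following. The case $k=2$ is the main theorem of [MMZ26].

**Theorem 3.1.** *Let $k\ge1$. Given a $k$-PDA, one can compute an NFA for the downward closure of its language in $(2k-1)$-fold exponential time.*

An NFA for $\{\mathtt a^\ell\}{\downarrow}$ needs more than $\ell$ states, so the next result shows that the bound is tight.

**Theorem 3.2.** *Let $k\ge1$. Given $n$ in unary, one can compute in polynomial time a $k$-PDA for $\{\mathtt a^{\exp_{2k-1}(n)}\}$.*

It follows also that the maximal length of a word in a finite $k$-PDA language is $(2k-1)$-fold exponential.

**Deterministic automata and comparisons.**

**Theorem 3.3.** *Given a $k$-PDA, one can compute a DFA for its downward closure in $2k$-fold exponential time. Some $k$-PDA of size polynomial in $n$ require $\exp_{2k}(n)$ states.*

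**Theorem 3.4.** *Downward closure inclusion and equivalence for $k$-PDA are $\mathsf{co}\text{-}(2k-1)\text{-}\mathsf{NEXP}$-complete.*

**Unsafe schemes.** The upper bounds carry over to safe schemes, but not to arbitrary ones. Let $F_0(x)=x+1$ and $F_{\ell+1}(x)=F_\ell^{x+1}(x)$. The function $n\mapsto F_n(n)$ is a version of Ackermann's function.

**Theorem 3.5.** *For each $n\ge1$ there is a word recursion scheme of order 6 and size polynomial in $n$ such that every NFA for its downward closure has more than $F_n(n)$ states.*

## 4 From stacks to terms

We interpret stacks as functions, in the manner of Damm and Goerdt [DG86].

**Terms.** Fix a finite set $Q$ of *states* and a number $m$. Let $D$ be the set of downward closed subsets of $\Sigma^{\le m}$, with concatenation truncated at length $m$. The number $m$ serves only to make all domains finite. None of our algorithms depends on it.

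Terms of *level 0* take values in $D^Q$. They are built from the least element $\bot$, the unary identity $\mathsf{nop}$, the union $\cup$, and two families of symbols:

- the constant $\langle q:a\rangle$, for $a\in\Sigma\cup\{\varepsilon\}$, whose value at $q$ is $\{a\}{\downarrow}\cap\Sigma^{\le m}$;
- the binary symbol $\langle q:q',q''\rangle$, which maps $(v,w)$ to the vector whose value at $q$ is $v(q')\,w(q'')$.

In both cases all other coordinates are empty.

Let $V_j$ be the set of values of level-$j$ terms. Terms of *level $j\ge1$* denote monotone maps $V_{j-1}\to V_{j-1}$. They use the symbols of level $j-1$, acting pointwise, together with the identity map $\mathsf{id}_j$ and composition $\circ_j$. Each $V_j$ is finite and ordered pointwise. We compare terms by their values $[\![\cdot]\!]$.

**Systems.** A *level-$j$ system* has productions $X\to g(X_1,\dots,X_d)$, where $g$ is a symbol of level $j$, a start nonterminal $S$, and a state $q_0$. We allow larger right-hand sides as abbreviations. The values $[\![X]\!]$ form the least solution of the inequalities $X\ge g(X_1,\dots,X_d)$. The system *represents* $L$ if, for every $m$,
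$$[\![S]\!](\bot)\cdots(\bot)(q_0)=L{\downarrow}\cap\Sigma^{\le m}.$$

**Lemma 4.1.** *From a $k$-PDA one can compute in polynomial time a system of level $r=k-1$ that represents its language.*

*Proof.* Let $Q$ be the set of pairs of control states, and take a nonterminal $X_\gamma$ for each stack letter $\gamma$. For each transition $(p,\gamma,a,\mathit{op},p')$ and all control states $q,q'$, we add a production for $X_\gamma$. Its right-hand side is empty except in one coordinate:

| $\mathit{op}$ | coordinate | value |
|---|---|---|
| $\mathsf{rew}_\delta$ | $(p,q)$ | $a\cdot X_\delta(p',q)$ |
| $\mathsf{push}_i$, $i\le r$ | $(p,q)$ | $a\cdot(X_\gamma\circ_{r-i+1}X_\gamma)(p',q)$ |
| $\mathsf{pop}_i$, $i\le r$ | $(p,q)$ | $a\cdot\mathsf{id}_{r-i+1}(p',q)$ |
| $\mathsf{push}_k$ | $(p,q)$ | $a\cdot X_\gamma(p',q')\cdot X_\gamma(q',q)$ |
| $\mathsf{pop}_k$ | $(p,p')$ | $a$ |

Interpret $i$-stacks in $V_{r-i}$ by $[\![\gamma]\!]=[\![X_\gamma]\!]$ and $[\![s:t]\!]=[\![s]\!]([\![t]\!])$. Here $s$ is the top element, and the empty sequence denotes $\bot$. For an $r$-stack $s$, let $L(p,s,q)$ contain the words that can be read while removing $s$ from the top of the $k$-stack and moving from $p$ to $q$. We claim that $[\![s]\!](p,q)=L(p,s,q){\downarrow}\cap\Sigma^{\le m}$. Applied to the initial stack, this gives the lemma.

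The inclusion $\supseteq$ follows by induction on runs. For the converse, write $x\lhd s$ for an $r$-stack $s$ if $x(p,q)\subseteq L(p,s,q){\downarrow}$ for all $p,q$. For a stack $s$ of smaller order, write $x\lhd s$ if $y\lhd t$ implies $x(y)\lhd s:t$. Only $\bot$ is related to the empty sequence. If $X_\gamma\lhd\gamma$ for all $\gamma$, then each right-hand side in the table is related to its letter $\gamma$. For instance, for $\mathsf{push}_i$, the relations $x\lhd s$ and $y\lhd t$ give $x(x(y))\lhd s:s:t$. So the property holds for all approximants of the least solution. ∎

The next four sections prove the following step.

**Proposition 4.2.** *Fix $1\le j\le i$. From a level-$j$ system of size at most $\exp_i(n)$ with $|Q|\le n$, one can compute in time $\exp_{i+1}(n^{O(1)})$ a level-$(j-1)$ system over the same $Q$ such that $[\![S']\!]=[\![S]\!](\bot)$ for every $m$.*

## 5 The types of paths

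An *input* for a level-0 term is a state. An input for a term of level $j\ge1$ is a term of level $j-1$.

**Applying a term.** Let $P$ have level $j\ge1$ and input $x$. For each node $\nu$ of $P$, with children $\nu_1,\dots,\nu_d$, we define terms $\mathrm{in}(\nu)$ and $\mathrm{out}(\nu)$ of level $j-1$. At the root, $\mathrm{in}(\nu)=\mathsf{nop}(x)$. The other rules are as follows.

- At $\mathsf{id}_j$: $\mathrm{out}(\nu)=\mathsf{nop}(\mathrm{in}(\nu))$.
- At $\circ_j$: $\mathrm{out}(\nu)=\mathsf{nop}(\mathrm{out}(\nu_1))$, $\mathrm{in}(\nu_1)=\mathsf{nop}(\mathrm{out}(\nu_2))$ and $\mathrm{in}(\nu_2)=\mathsf{nop}(\mathrm{in}(\nu))$.
- At any other symbol $g$: $\mathrm{out}(\nu)=g(\mathrm{out}(\nu_1),\dots,\mathrm{out}(\nu_d))$ and $\mathrm{in}(\nu_l)=\mathsf{nop}(\mathrm{in}(\nu))$.

The term $P\cdot x=\mathrm{out}(\text{root})$ has value $[\![P]\!]([\![x]\!])$. In it, the root of a copy of $\mathrm{out}(\nu)$ is a *call* to $\nu$, and the root of a copy of $\mathrm{in}(\nu)$ is a *return* from $\nu$. Each branch of $P\cdot x$ is a well-nested sequence of calls and returns, possibly followed by a branch of $x$.

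**Sorts, points and types.** By induction on the level, we define the *point* of each node and the *type* $\mu(\nu,\lambda)$ of each path in a term with an input. The *sort* of a term maps the sort of the input to the point of the root. A state is its own sort.

At level 0, the root receives the input state. The children of $\langle q:q',q''\rangle$ receive $q'$ and $q''$, and other nodes pass their state on. The point of a node records its state and whether its value at that state is empty. An edge is *dead* if it leaves a node $\langle q:q',q''\rangle$ whose state is not $q$ or whose other child has empty value. The type of a path records the points of its ends and whether it has a dead edge.

At level $j\ge1$, we collect types of level $j-1$, over all inputs, into three sets:

- $\mathrm{Th}(\nu)$, for the paths from a call to $\nu$ to a return from $\nu$;
- $\mathrm{Dn}(\nu,\lambda)$, for the paths from a call to $\nu$ to a call to $\lambda$;
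- $\mathrm{Up}(\nu,\lambda)$, for the paths from a return from $\lambda$ to a return from $\nu$.

The point of $\nu$ consists of the sorts of $\mathrm{in}(\nu)$ and $\mathrm{out}(\nu)$, and of $\mathrm{Th}(\nu)$. The type $\mu(\nu,\lambda)$ consists of the two points, $\mathrm{Dn}(\nu,\lambda)$ and $\mathrm{Up}(\nu,\lambda)$.

Types with matching end points can be multiplied. At level 0 the flags are joined. At higher levels the sets $\mathrm{Dn}$ are multiplied in the given order, and the sets $\mathrm{Up}$ in reverse order. Let $M_j$ be the set of types of level $j$, including those of empty paths.

**Lemma 5.1.** *At each fixed level $j$:*

1. *The type of a concatenation of paths is the product of their types.*
2. *The point of a node, the input sorts of its children and the types of its outgoing edges are determined by its symbol, its input sort and the points of its children.*
3. *A node $\mathsf{nop}$, or a node $\cup$ whose children have equal points, has the point of its children. Its outgoing edges have the type of an empty path.*
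4. *There are at most $\exp_j(|Q|^{O(1)})$ points and types, and at most $\exp_{j+1}(|Q|^{O(1)})$ sorts.*

*Proof.* Level 0 is immediate, so let $j\ge1$. If $\nu\le\lambda\le\kappa$, a path from a call to $\nu$ to a call to $\kappa$ passes through exactly one call to $\lambda$. The same holds for returns. This gives (1).

For (2), let $I$ stand for the set of types of empty paths at the root of the relevant term.

- At $\mathsf{id}_j$, we have $\mathrm{Th}(\nu)=I$.
- At $\circ_j$, we have $\mathrm{Th}(\nu)=\mathrm{Th}(\nu_1)\mathrm{Th}(\nu_2)$. The pairs $(\mathrm{Dn},\mathrm{Up})$ of the two edges are $(I,\mathrm{Th}(\nu_2))$ and $(\mathrm{Th}(\nu_1),I)$.
- At another symbol, let $E_l$ be the set of types of the $l$-th edge at the root of $\mathrm{out}(\nu)$. Then $\mathrm{Th}(\nu)=\bigcup_lE_l\,\mathrm{Th}(\nu_l)$, and the $l$-th edge has the pair $(E_l,I)$.

By induction, $E_l$ and the sorts involved are determined as claimed. The last rule also gives (3).

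For (4), suppose level $j-1$ has $s$ sorts. Then level $j$ has at most $p=s^2\,2^{|M_{j-1}|}$ points, $p^2\,4^{|M_{j-1}|}$ types and $p^s$ sorts. ∎

These rules let us compute all points and types of level $j$ in $j$-fold exponential time. Their number depends on $Q$ alone, which does not grow when we lower the level.

## 6 Pumping

**Loops.** Adjoining a zero for mismatched products makes $M_j$ a semigroup of size $h_j=|M_j|+1$. Splits of level-$j$ terms will always have ranks in $\{1,\dots,h_j\}$. Put $K_0=1$ and
$$R_j=((K_j+1)h_j)^{h_j},\qquad A_j=h_jR_{j-1},\qquad Z_j=(h_j+2)A_j+1,\qquad K_j=2Z_j,$$
where the last three apply for $j\ge1$. By induction, $K_j$ is $j$-fold and $R_j$ is $(j+1)$-fold exponential in $|Q|$.

Fix a level-$j$ term with an input and a split. A pair $\nu<\lambda$ is a *loop of rank $\rho$* if there is a node $\kappa\le\nu$ of rank $\rho$, its *anchor*, such that:

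- no node in $[\kappa,\lambda]$ has rank above $\rho$;
- at least $K_j$ nodes in $(\nu,\lambda]$ have rank $\rho$;
- $\mu(\kappa,\nu)=\mu(\kappa,\lambda)$.

In particular, $\nu$ and $\lambda$ have the same point.

**Lemma 6.1.** *Among any $R_j$ nodes on a branch, two form a loop.*

*Proof.* We show that $((K_j+1)h_j)^\rho$ nodes suffice if the interval they span has only ranks up to $\rho$. This is vacuous for $\rho=0$. Otherwise, divide the nodes into $(K_j+1)h_j$ equal consecutive groups. By induction we may assume that each group spans a node of rank $\rho$. Let $\kappa$ be such a node for the first group. Take the last node of every $(K_j+1)$-st group. Two of these $h_j$ nodes have the same value of $\mu(\kappa,\cdot)$, and they form a loop. ∎

**Simulations.** Let $P$ and $T$ be level-$j$ terms with the same input, and fix a split of $P$. We say that $T$ *simulates* $P$ if certain nodes of $T$ can be placed *over* nodes of $P$ with the same point, as follows. The root is over the root. Each placed node $\tau$, say over $\lambda$, is of one of two kinds:

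- A *copy* has the symbol of $\lambda$, and its children are placed over those of $\lambda$.
- A *rewind* comes with a loop $(\nu,\lambda)$ and a proper descendant $\tau'$ such that $\mu(\tau,\tau')=\mu(\nu,\lambda)$. The node $\tau'$ is placed over $\nu$.

No other nodes are placed. Thus $T$ follows $P$, but after a loop it may insert a detour and go back to the start of the loop. Different loops may overlap arbitrarily.

**Lemma 6.2.** *If $T$ simulates $P$, then on the given input the value of $T$ is at least that of $P$.*

The proof is in Appendix A. It shows that $T\cdot x$ simulates $P\cdot x$, which reduces the claim to level 0.

**Contexts with many holes.** In the next lemma, all holes of a context are filled by the same term.

**Lemma 6.3.** *Let $c_1,\dots,c_N,z$ be level-$j$ contexts, where $N\ge R_j$, and let $t$ be a term of sort $b$. Suppose that each context, filled by $t$, has sort $b$. Suppose also that the types of its root-to-hole paths, over all inputs, form the same set $\Delta=\Delta\Delta$. Then $c[t]\le czc[t]$ for $c=c_1\cdots c_N$.*

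*Proof.* Fix an input and a split of $P=c[t]$. Call the roots of the copies of the $c_i$ *boundaries*. On each branch, let $T=czc[t]$ copy $P$ until it reaches a boundary $\lambda$ that forms a loop with an earlier boundary $\nu$. By Lemma 6.1, no branch leaves $c$ before this happens.

Say $\nu$ is the root of a copy of $c_i$. Consider the paths in $T$ from the current node to the copies of $c_i$ in the second $c$. Their types form the set $\Delta$, which contains $\mu(\nu,\lambda)$. We rewind along a path of that type. The subterm reached equals the subterm at $\nu$, so from there we only copy. Lemma 6.2 now applies. ∎

**Contexts with one hole.** From now on $j\ge1$ and $N=R_{j-1}$. Let $C$ be a level-$j$ context with one hole $\lambda$. Once the input sort and the point at the hole are fixed, the *type* of $C$ is that of its root-to-hole path.

The context $C$ gives two contexts of level $j-1$. The first is $C^\uparrow[x]=\mathrm{in}(\lambda)$, whose holes are the copies of the input $x$. The second, $C^\downarrow_x$, is $\mathrm{out}(\text{root})$ with holes at the calls to $\lambda$. Up to $\mathsf{nop}$ nodes,
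$$C[t]\cdot x=C^\downarrow_x\big[t\cdot C^\uparrow[x]\big].\tag{2}$$
The root-to-hole types of these two contexts are the sets $\mathrm{Up}$ and $\mathrm{Dn}$ in the type of $C$.

**Proposition 6.4.** *Let $u_1,\dots,u_{2N},z$ be one-hole contexts of the same idempotent type, with end point $p=(a,b,\Theta)$. Put $u=u_1\cdots u_{2N}$. For all $x$ of sort $a$ and $y$ of sort $b$,*
$$u^\uparrow[x]\le(uzu)^\uparrow[x]\qquad\text{and}\qquad u^\downarrow_x[y]\le(uzu)^\downarrow_x[y].$$
*Hence $u[t]\cdot x\le uzu[t]\cdot x$ whenever the root of $t$ has point $p$.*

*Proof.* The first inequality is Lemma 6.3 at level $j-1$. Write $u=vw$ with $N$ factors in each half, and put $x_1=v^\uparrow[x]$ and $x_2=(vwzv)^\uparrow[x]$. Lemma 6.3 also gives $x_1\le x_2$. With $z'=(zv)^\downarrow_{u^\uparrow[x]}$, we obtain
$$u^\downarrow_x[y]=v^\downarrow_xw^\downarrow_{x_1}[y]\le v^\downarrow_xw^\downarrow_{x_1}z'w^\downarrow_{x_1}[y]\le v^\downarrow_xw^\downarrow_{x_1}z'w^\downarrow_{x_2}[y]=(uzu)^\downarrow_x[y].$$
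The two steps use Lemma 6.3 and monotonicity. The last claim follows from (2). ∎

## 7 Summarizing paths

**Annotating the system.** Fix a level-$j$ system. Add the productions $X\to\bot$ and $X\to X\cup X$ for all $X$. This does not change the least solution, and $[\![X]\!]$ becomes the greatest value of a term derived from $X$.

Next, replace the nonterminals by pairs $Y=(X,p)$, where $p$ is a point. Keep the productions that obey the rules of Lemma 5.1, and remove the pairs that derive no term. Then $Y$ derives exactly those terms of $X$ whose root has point $p$ on the input sort recorded in $p$. By Lemma 5.1(3), the production $Y\to Y\cup Y$ survives. So $Y$ derives a term $\mathrm{top}(Y)$ of greatest value.

A pair $(S,p)$ is *initial* if its input sort is the sort of $\bot$. Then $[\![S]\!](\bot)$ is the maximum of $[\![\mathrm{top}(Y)]\!](\bot)$ over the initial pairs $Y$.

**The path monoid.** Form a graph on the pairs $Y$, with one edge for each production and each argument position. From now on, the type of a path in this graph also records its first and last vertex. Together with $0$ and $1$, the types of nonempty paths form a monoid $M$.

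We have $\mathsf{len}(M)=O(|M_{j-1}|^2)$. Indeed, in an embedded max-monoid, all elements other than $0$ and $1$ share their end vertices. They are therefore determined by $(\mathrm{Dn},\mathrm{Up})$. Subsets of $M_{j-1}$ act faithfully by right multiplication on $M_{j-1}$, as Boolean matrices. After transposing the matrix of $\mathrm{Up}$, we can apply Theorem 2.2 in dimension $2|M_{j-1}|$.

**Markers.** Let $e\in M\setminus\{0,1\}$ be idempotent, so that $e$ is the type of a cycle at some $Y$. Take a shortest such cycle, complete it to a context using side terms of least height, and repeat that context $2N$ times. Call the result $u_e$.

We add a production $Y\to\Omega_e(Y)$, in which $\Omega_e(t)$ abbreviates $u_e[t]$. It contributes a single edge $\Omega_e$ of type $e$, which we call a *marker*. Terms derived with these extra productions are *marked terms*.

An *$e$-chain* is a sequence of consecutive nonempty paths, each of idempotent type $e$. It is *bare* if it consists of $2N+2$ paths and contains no marker $\Omega_f$ with $f\le_{\mathcal J}e$.

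**Lemma 7.1.** *On inputs of the sort recorded in $Y$, every term derived from $Y$ is dominated by a marked term derived from $Y$ that has no bare chain.*

*Proof.* We treat the $\mathcal J$-classes one at a time, each before those below it. For a class $J$, cut the current term at all markers $\Omega_f$ with $f$ in or below $J$. This divides it into pieces, which are contexts with several holes.

We claim that each piece $U$ is dominated, whatever terms with the prescribed points fill its holes, by a context of the following form. It consists of connected parts of $U$, joined by new markers $\Omega_e$ with $e\in J$, and no part contains a bare chain whose idempotent is in $J$.

We use induction on the number of edges of $U$. Suppose $U$ contains a bare $e$-chain $w_1\cdots w_{2N+2}$ with $e\in J$. Let $\nu<\lambda$ be the ends of $w_2\cdots w_{2N+1}$, and let $u$ be the context between them. Replace the subterm at $\lambda$ by $\Omega_e$ applied to the subterm at $\nu$. This turns $u[t]$ into $u\,u_e\,u[t]$, so by Proposition 6.4 the value does not decrease. The piece above the new marker lacks $w_{2N+2}$, and the piece below it lacks $w_1$. Both have fewer edges than $U$, which proves the claim.

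After all pieces are treated, no bare chain for $J$ remains. A chain whose idempotent lies in an earlier class cannot contain a new marker. It is therefore a copy of an old chain, and is not bare. ∎

**Summaries.** The *summary* of a path is computed edge by edge. To obtain $s\ast\alpha$ from a summary $s$ and an edge $\alpha$, append $\alpha$. If the result ends with a factor $\Omega_ez\Omega_e$ of type $e$, replace the longest such factor by $\Omega_e$. Summarizing preserves types, and a summary has no factor $\Omega_ez\Omega_e$ of type $e$. Put
$$B=\big((2N+2)(|M|^2+1)|M|^4\big)^{\mathsf{len}(M)}.$$

**Lemma 7.2.** *The summary of a path without bare chains has length less than $B$.*

*Proof.* A replacement creates no bare chain. Indeed, suppose a bare $f$-chain contains the remaining marker $\Omega_e$, so that $e\not\le_{\mathcal J}f$. Each deleted marker $\Omega_g$ satisfies $e\le_{\mathcal J}g$, and hence $g\not\le_{\mathcal J}f$. Undoing the replacement therefore gives a bare chain.

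Now suppose the summary has length at least $B$. By Theorem 2.2, it contains an $e$-chain made of $|M|^2+1$ groups of $2N+2$ paths. Each group contains a marker $\Omega_f$ with $f\le_{\mathcal J}e$. Record $f$ and the type $a$ of the prefix of the chain that ends with this marker. Two groups have the same record.

Let $\Omega_fz\Omega_f$ be the factor from the first of these two markers to the second, and let $g$ be the type of $z\Omega_f$. Then $ag=a$. We also have $a\in Mf$ and $f\le_{\mathcal J}e\le_{\mathcal J}a$, so $f\in Ma$. Hence $fg=f$. The factor thus has type $f$, which is impossible in a summary. ∎

## 8 Building the system of lower level

**Definition of the system.** For each summary $s$ of length less than $B$ that starts at an initial vertex, we take nonterminals $I_s$ and $O_s$. They stand for the input and the output at the end of $s$. For each empty $s$, we add $S'\to O_s$ and $I_s\to\bot$.

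Let $s$ end at $Y$. Consider a production of $Y$ with edges $\alpha_1,\dots,\alpha_d$, and put $s_l=s\ast\alpha_l$. If all $s_l$ have length less than $B$, we add productions according to its symbol:

- for $\mathsf{id}_j$: $O_s\to I_s$;
- for $\circ_j$: $O_s\to O_{s_1}$, $I_{s_1}\to O_{s_2}$ and $I_{s_2}\to I_s$;
- for a symbol $g$ of level $j-1$: $O_s\to g(O_{s_1},\dots,O_{s_d})$ and $I_{s_l}\to I_s$;
- for $\Omega_e$: $O_s\to(u_e)^\downarrow_{I_s}[O_{s_1}]$ and $I_{s_1}\to u_e^\uparrow[I_s]$.

**Correctness of the construction.**

**Lemma 8.1.** $[\![S]\!](\bot)\le[\![S']\!]$.

*Proof.* By Lemmas 7.1 and 7.2, the value $[\![S]\!](\bot)$ is attained by a marked term in which every path from the root has a summary of length less than $B$. Let $t$ be a subterm whose path has summary $s$. By induction on $t$, the productions give $[\![t]\!](x)\le[\![O_s]\!]$ for all $x\le[\![I_s]\!]$. For a marker this uses (2). At the root we obtain the lemma. ∎

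For the converse, we give each marker a larger meaning, under which summarizing loses nothing.

**Lemma 8.2.** *For each marker $\Omega_e$ there is a derivable context $\omega_e=u_ez_eu_e$, with $z_e$ of type $e$, that has the following property. If $z$ is derivable and $\omega_ez\omega_e$ has type $e$, then $(\omega_ez\omega_e)^\uparrow$ and $\omega_e^\uparrow$ agree on all terms of the input sort of $e$.*

*Proof.* Consider the maps $C^\uparrow$ for derivable contexts $C$ of type $e$. They act on the values of terms of that input sort, and form a finite semigroup. Choose $C$ with $C^\uparrow$ in its minimal ideal. Let $\omega_e$ be a power of $u_eCu_e$ such that $\eta=\omega_e^\uparrow$ is idempotent.

Then $y=(\omega_ez\omega_e)^\uparrow$ satisfies $y=\eta y\eta$, so it lies in a finite group with identity $\eta$. Apply Proposition 6.4 with $u=\omega_e^{2N}$ and middle context $\omega_ez\omega_e$. It gives $\eta\le y$. Therefore $\eta\le y\le y^2\le\cdots$. Since some power of $y$ is $\eta$, we get $y=\eta$. ∎

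The context $\omega_e$ depends on $m$, but it is used only in the proof.

**Lemma 8.3.** $[\![S']\!]\le[\![S]\!](\bot)$.

*Proof.* Let $s$ be a summary ending at $Y$. Turn it into a context $C_s$ by using the terms $\mathrm{top}(\cdot)$ as side terms and $\omega_e$ for each marker $\Omega_e$. Put $x_s=C_s^\uparrow[\bot]$. Assign to $I_s$ the value of $x_s$, to $O_s$ that of $\mathrm{top}(Y)\cdot x_s$, and to $S'$ the value $[\![S]\!](\bot)$. It suffices to show that this assignment satisfies all inequalities.

For an ordinary production $Y\to g(Y_1,\dots,Y_d)$, no factor is deleted from the summaries. The inequalities for the $I_{s_l}$ are then equalities. The one for $O_s$ holds because $Y$ derives $g(\mathrm{top}(Y_1),\dots,\mathrm{top}(Y_d))$.

For a marker, Lemma 8.2 shows that $x_{s_1}$ has the value of $\omega_e^\uparrow[x_s]$, whether or not a factor is deleted. Proposition 6.4 now gives $u_e^\uparrow[x_s]\le x_{s_1}$. It also gives
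$$(u_e)^\downarrow_{x_s}[\mathrm{top}(Y)\cdot x_{s_1}]\le(\omega_e)^\downarrow_{x_s}[\mathrm{top}(Y)\cdot x_{s_1}]=\omega_e[\mathrm{top}(Y)]\cdot x_s\le\mathrm{top}(Y)\cdot x_s.$$
The inequalities for empty summaries are immediate. ∎

**Putting it all together.** Under the assumptions of Proposition 4.2, the size of the annotated system, $|M|$ and $N$ are $i$-fold exponential. The number $\mathsf{len}(M)$ is $(j-1)$-fold exponential. Since $j\le i$, the bound $B$ is $i$-fold exponential, and the number of summaries is $(i+1)$-fold exponential.

Each $u_e$ has $i$-fold exponential height, and hence $(i+1)$-fold exponential size. The right-hand sides involving $u_e$ can be written with two auxiliary nonterminals per node of $u_e$. So the new system can be computed in $(i+1)$-fold exponential time, which proves Proposition 4.2.

*Proof of Theorem 3.1.* Start with the system of level $r=k-1$ from Lemma 4.1. Apply Proposition 4.2 with $(j,i)=(r,r),(r-1,r+1),\dots,(1,2r-1)$. The result is a level-0 system of $2r$-fold exponential size. Read as a context-free grammar with nonterminals $(X,q)$, it has the same downward closure as the given automaton. The exponential-time construction of [BLS15, Corollary 6] yields the NFA, and $2r+1=2k-1$. ∎

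## 9 Lower bounds

**NFA size.** We prove Theorem 3.2. For $k=1$, repeated doubling suffices. For $k\ge2$, we give a safe scheme that counts to $\exp_{k-1}(n)$ and squares a Church numeral at each step. Encoding large numbers as functions is standard; see, for example, [KO11].

A bit is a term of type $o\to o\to o$. It returns its first argument for 0 and its second for 1. A *1-number* is an $n$-tuple $\bar b$ of bits, least significant first. An *$(\ell+1)$-number* maps $\ell$-numbers to bits, with the least significant bit at the largest position. Thus $\ell$-numbers have order $\ell$ and range over $[0,\exp_\ell(n))$. The following rules define zero, the test for the maximum, and the successor. A superscript selects a component of a tuple.

$$\begin{aligned}
\mathsf{Zero}_1^i\,x\,y&\to x\\
\mathsf{Max}_1\,\bar b\,x\,y&\to b_1\,x\,(b_2\,x\,(\cdots(b_n\,x\,y)))\\
\mathsf{Succ}_1^i\,\bar b\,x\,y&\to b_1\,(b_i\,x\,y)\,(\cdots(b_{i-1}\,(b_i\,x\,y)\,(b_i\,y\,x)))\\
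\mathsf{Zero}_{\ell+1}\,p\,x\,y&\to x\\
\mathsf{Ones}_{\ell+1}\,f\,p\,x\,y&\to f\,p\,x\,\big(\mathsf{Max}_\ell\,p\,(\mathsf{Ones}_{\ell+1}\,f\,(\mathsf{Succ}_\ell\,p)\,x\,y)\,y\big)\\
\mathsf{Max}_{\ell+1}\,f\,x\,y&\to\mathsf{Ones}_{\ell+1}\,f\,\mathsf{Zero}_\ell\,x\,y\\
\mathsf{Succ}_{\ell+1}\,f\,p\,x\,y&\to\mathsf{Max}_\ell\,p\,\big(\mathsf{Ones}_{\ell+1}\,f\,(\mathsf{Succ}_\ell\,p)\,(f\,p\,x\,y)\,(f\,p\,y\,x)\big)\,(f\,p\,y\,x)
\end{aligned}$$

Here $\mathsf{Ones}\,f\,p$ tests whether all bits of $f$ from position $p$ onwards are 1.

Let $\sigma_0=o$ and $\sigma_{\ell+1}=\sigma_\ell\to\sigma_\ell$. For $\ell\ge2$, define $\mathsf{Two}_\ell:\sigma_\ell$ by $\mathsf{Two}_\ell\,g\,x\,\bar y\to g\,(g\,x)\,\bar y$. With $p$ a $(k-1)$-number and $g:\sigma_{k-1}$, add

$$\begin{aligned}
G\,p\,g\,\bar y&\to\mathsf{Max}_{k-1}\,p\,\big(G\,(\mathsf{Succ}_{k-1}\,p)\,(G\,(\mathsf{Succ}_{k-1}\,p)\,g)\,\bar y\big)\,\big(\mathsf{Two}_k\,(\mathsf{Two}_k\,g)\,\bar y\big)\\
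S&\to G\,\mathsf{Zero}_{k-1}\,\mathsf{Two}_{k-1}\cdots\mathsf{Two}_2\,\mathtt a\,\mathsf{end}.
\end{aligned}$$

The scheme has order $k$ and polynomial size. It is safe by inspection; note that $p$ and $g$ both have order $k-1$.

The term $G\,p$ is the Church numeral 4 when $p$ is maximal, and otherwise it is the square of $G\,(p+1)$. So $G\,0$ is the numeral $\exp_{k+1}(n)$. Applying a numeral $c$ to $\mathsf{Two}$ gives the numeral $2^c$, and this happens $k-2$ times. The only word generated is therefore $\mathtt a^{\exp_{2k-1}(n)}$. ∎

**DFA size and computational hardness.** We use two general results. Suppose a language class is closed, in polynomial time, under rational transductions and under substituting one of its languages for a letter. Suppose also that $\{\mathtt a^{f(n)}\}$ can be constructed in polynomial time, where $f(p(n))\ge f(n)^2$ for some polynomial $p$. Then:

- downward closure inclusion and equivalence are $\mathsf{coNTIME}(f)$-hard [Zet16, Theorem 15];
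- some languages with polynomial-size descriptions need $2^{f(n)}$ DFA states for their downward closure [MMZ26, full version, appendix on the DFA lower bound].

The closure properties hold for $k$-PDA, as already used in [Zet16, Corollary 18]. Theorem 3.2 supplies $f=\exp_{2k-1}$. With padding, this gives the lower bounds in Theorems 3.3 and 3.4. The upper bounds follow from Theorem 3.1, by determinization and because both comparison problems are in $\mathsf{coNP}$ for NFAs [BLS15, KNS16]. ∎

**Unsafe schemes: overview.** We turn to Theorem 3.5. Uezato [Uez26] showed that an unsafe scheme can keep a pool of names and repeatedly rebuild it with a fixed number of draws. A final listing of the names then certifies that none was lost. He used this to prove hardness of membership. We nest his mechanism so that one very long word becomes maximal in the subword order.

**The program.** A *pool* is a list of *names* over $\{\mathtt a,\mathtt b\}$, each tagged fresh or used. *Drawing* chooses an entry nondeterministically without removing it. The program has a global number $x$. Procedure 0 increments $x$. For $1\le\ell\le n$, procedure $\ell$ does the following.

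1. Set $x_\ell:=x$. Form a pool $P_\ell$ of $x_\ell+1$ fresh names, each chosen from $\{\mathtt a,\mathtt b\}^{x_\ell}$.
2. Repeat any number of times:
   - Draw one fresh entry from $P_\ell$ and tag it used.
   - Draw $x_\ell$ further entries from $P_\ell$, keeping their tags.
   - Let these $x_\ell+1$ entries be the new $P_\ell$.
   - Run procedure $\ell-1$ and print $\mathtt c_\ell$.
3. Print $\mathtt d_\ell$. Draw $x_\ell+1$ entries from $P_\ell$ and print their names.

The main program runs procedure $n$ with $x=n$. Let $L$ be the set of its outputs.

**A long maximal word.** Let $\alpha(x)$ be a concatenation of $x+1$ distinct words from $\{\mathtt a,\mathtt b\}^x$. Put $w_0(x)=\varepsilon$ and
$$w_\ell(x)=\Big(\prod_{i=0}^{x}w_{\ell-1}\big(F_{\ell-1}^i(x)\big)\,\mathtt c_\ell\Big)\,\mathtt d_\ell\,\alpha(x).$$
Started with $x$, procedure $\ell$ can print $w_\ell(x)$.

**Lemma 9.1.** *If a run of procedure $\ell$ started with $x$ prints a superword of $w_\ell(x)$, then it prints exactly $w_\ell(x)$ and ends with the value $F_\ell(x)$.*

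*Proof.* The case $\ell=0$ is clear. Otherwise, the run prints $\mathtt d_\ell$ once, followed by exactly $|\alpha(x)|$ letters. These letters must spell $\alpha(x)$. So the last pool has $x+1$ distinct names.

Every pool has $x+1$ entries and takes its names from the previous pool. Hence every pool contains each of these names exactly once. Each iteration therefore reduces the number of fresh names by one, so there are at most $x+1$ iterations.

The letters $\mathtt c_\ell$ now force exactly $x+1$ iterations. They also force the $i$-th factor $w_{\ell-1}(\cdot)$ to embed into the output of the $i$-th call. We apply the induction hypothesis to these calls from left to right. ∎

So $w_n(n)$ is maximal in $L{\downarrow}$. It contains $F_n(n)-n$ letters $\mathtt c_1$ and ends with $\alpha(n)$, so its length is at least $F_n(n)$. An NFA for $L{\downarrow}$ with at most $F_n(n)$ states would repeat a state on this word, and would accept a proper superword.

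**The scheme.** It remains to express the program at order 6. We write $+$ for choice and $\mathsf{div}$ for divergence. Names have type $W=o\to o$. Pools have type $\Pi=(W\to o)\to(W\to o)\to o$. A pool passes a chosen name to its first continuation if the name is fresh, and to its second otherwise. Define

$$\begin{aligned}
\mathsf{nil}&=\lambda f\,u.\ \mathsf{div}\\
\mathsf{fresh}\,y\,P&=\lambda f\,u.\ f\,y+P\,f\,u\\
\mathsf{used}\,y\,P&=\lambda f\,u.\ u\,y+P\,f\,u\\
\mathsf{draw}\,P\,\kappa&=\lambda P'.\ P\,(\lambda y.\,\kappa\,(\mathsf{fresh}\,y\,P'))\,(\lambda y.\,\kappa\,(\mathsf{used}\,y\,P')).
\end{aligned}$$

The number $x$ is stored as two terms. The term $\mathsf{gen}_x$ is the pool of all names of length $x$, and $\mathsf{rep}_x$ performs $x$ draws:

$$\begin{aligned}
\mathsf{gen}_0&=\lambda f\,u.\ f\,(\lambda z.z)&\qquad\mathsf{gen}_{x+1}&=\lambda f\,u.\ \mathsf{gen}_x\,\big(\lambda y.\,f\,(\mathtt a\circ y)+f\,(\mathtt b\circ y)\big)\,u\\
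\mathsf{rep}_0&=\lambda P\,\kappa.\ \kappa&\mathsf{rep}_{x+1}&=\lambda P\,\kappa.\ \mathsf{draw}\,P\,(\mathsf{rep}_x\,P\,\kappa).
\end{aligned}$$

Names contain no unresolved choices, so copying a name preserves it. Let $\kappa:\Pi\to o$ be the rest of the program. The pool operations of the three steps are
$$\mathsf{rep}_{x_\ell+1}\,\mathsf{gen}_{x_\ell}\,\kappa\,\mathsf{nil},\qquad P_\ell\,\big(\lambda y.\,\mathsf{rep}_{x_\ell}\,P_\ell\,\kappa\,(\mathsf{used}\,y\,\mathsf{nil})\big)\,(\lambda y.\,\mathsf{div}),\qquad\mathsf{rep}_{x_\ell+1}\,\tilde P_\ell\,\kappa\,\mathsf{nil}.$$
Here $\tilde P_\ell=\lambda f\,u.\ P_\ell\,(\lambda y.\,y\,(f\,y))\,(\lambda y.\,y\,(u\,y))$ prints each name as it is drawn.

Every procedure has a single call site, so no return stack is needed. We take one nonterminal for each of the $O(n)$ program locations, with the $O(n)$ variables as parameters. Pools have order 3, the continuation $\kappa$ has order 4, and $\mathsf{rep}_x$ has order 5. After $\lambda$-lifting, the scheme has order 6 and polynomial size. This proves Theorem 3.5. ∎

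## 10 Conclusion

Each additional order of pushdown storage costs exactly two exponentials in the size of a downward closure automaton. Without safety, no primitive-recursive bound holds from order 6 on. At order 2, safety does not restrict the class of word languages [AdMO05]. We leave open the complexity for unsafe schemes of orders 3 to 5, and whether Theorem 3.5 has a matching upper bound.

## A Proof of Lemma 6.2

We use induction on $j$.

At level 0, take the value of each node at its state. Along a path without dead edges these values decrease, because every nonempty set in $D$ contains $\varepsilon$. Let $\tau$ be over $\lambda$, where the path from the root to $\lambda$ has no dead edge. We show, from the leaves of $T$ upwards, that the value of $\tau$ contains that of $\lambda$.

For a copy, either an edge below $\lambda$ is dead and the value of $\lambda$ is empty, or the claim follows from the children. For a rewind, the values of $\tau,\tau',\nu,\lambda$ decrease in this order.

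Now let $j\ge1$, and write $h,A,Z$ for $h_j,A_j,Z_j$. Let $x$ be the input, and put $P'=P\cdot x$ and $T'=T\cdot x$. Fix any input for these two terms, and a split of $P'$. It suffices to show that $T'$ simulates $P'$.

A branch of $T'$ may cross a detour of $T$ twice, once while calling and once while returning. We arrange that each crossing happens just after the corresponding branch of $P'$ has completed a loop.

### A.1 Routes

Number the nodes of each class of $P$ by $0,1,2,\dots$ along each branch. The nodes numbered $1,Z+1,2Z+1,\dots$ are *heads*. A head, together with the next $Z-1$ nodes of its class on each branch, forms a *cell*.

A *route* is a path of $T$ between two placed nodes. It consists of copy steps and rewinds, and so traces a movement in $P$. A *$\rho$-route* uses only loops of rank at most $\rho$. Once it reaches a node of rank above $\rho$, it stays in the subtree of that node.

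Let $\nu$ have rank $\rho$. A $\rho$-route from $\nu$ is *straight* if it begins with a $(\rho-1)$-route to a node $\nu^+$ that directly follows $\nu$ in its class.

**Lemma A.1.** *Let $\nu$ and $\nu'$ lie on one branch of a cell. Every straight route from $\nu$ to $\nu'$ has type $\mu(\nu,\nu^+)$.*

*Proof.* A loop $(\alpha,\beta)$ with anchor $\kappa$ satisfies $\mu(\kappa,\beta)\mu(\alpha,\beta)=\mu(\kappa,\alpha)$. Consequently, a route of type $g$ from $\alpha$ to $\beta$ satisfies
$$\mu(\gamma,\alpha)\,g=\mu(\gamma,\beta)$$
whenever $\gamma$ is an ancestor of $\alpha$ and of all anchors used.

Taking $\gamma=\nu$ shows that the initial part of our route has type $\mu(\nu,\nu^+)$. Let $g$ be the type of the rest, and let $\gamma$ be node 0 of the class. The route meets no node of rank above $\rho$, so $\gamma$ is an ancestor of all its anchors. Hence $\mu(\gamma,\nu^+)\,g=\mu(\gamma,\nu')$. By (1), the right-hand side equals $\mu(\gamma,\nu^+)$. Multiply on the left by $\mu(\nu,\nu^+)$ and use (1) again. ∎

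### A.2 Tracks

Write $\sqsubseteq$ for the ancestor order of $P'$. A call $c$ is *pending* at a node $v$ if $c\sqsubseteq v$ and no proper ancestor of $v$ is the matching return. A call $c'$ is *inside* $c$ if $c$ is pending at $c'$. If moreover $c\ne c'$, then $c$ is *above* $c'$. The calls pending at a call to $\nu$ correspond to the ancestors of $\nu$. Calls inherit ranks, cells and heads from $P$.

A *track* is a sequence of pairs $(c,\tau)$, where $c$ is a call to a node of $P$ and $\tau$ is over that node. It starts with the two roots and grows by *leaps* and *descents*. Each leap has a head, a middle and a landing, all of which are calls. A leap is *alive* if no later leap on the track has a head above its own.

Suppose the track ends in $(c_d,\tau)$, where $c_d$ lies in a cell. Let $c_0,\dots,c_d$ be the pending calls of that cell, to the nodes $\nu_0,\dots,\nu_d$. The track *leaps* if some $i$ with $A\le i<d$ satisfies the following conditions.

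- **(L1)** The pair $(c_i,c_d)$ is a loop of $P'$.
- **(L2)** No alive leap with head above $c_0$ has its middle in the interval $(c_i,c_d]$ of $P'$.
- **(L3)** There is a straight route of type $\mu(\nu_i,\nu_d)$ from $\tau$ to a node over $\nu_0$.

Take the least such $i$ and a longest such route, ending at $\tau^*$. The next pair is then $(c_0,\tau^*)$. This leap has head $c_0$, middle $c_A$, landing $c_i$, and the rank of the cell.

If a track ending in $(c,\tau)$ does not leap and $\tau$ is a copy, it may *descend*. The next pair consists of any call directly inside $c$ and the corresponding child of $\tau$.

A segment of a track determines a route, and a leap of rank $\rho$ contributes a $\rho$-route.

**Lemma A.2.** *Let a segment of a track start at a call $c$, stay inside $c$, and end at $c'$. Suppose that no pending call from $c$ to $c'$ has rank above $\rho$.*

1. *All leaps of the segment have rank at most $\rho$.*
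2. *Suppose also that $c$ has rank $\rho$ and is not revisited, and that a further call of rank $\rho$ inside $c$ is pending at $c'$. Then the segment is straight, and the first such call is the call to $\nu^+$.*

*Proof.* The head of the last leap of rank above $\rho$ would be inside $c$ and still pending at $c'$. This proves (1).

For (2), consider the first call of rank at least $\rho$ visited after $c$. It stays pending, since a leap to a call above it would need a head of rank at least $\rho$ strictly between the two. All earlier leaps of the segment start at calls of rank below $\rho$. ∎

**Lemma A.3.** *A leap never has the same head as an earlier leap that is still alive.*

*Proof.* Otherwise, by Lemma A.2(1), the track after the first leap, up to and including the second, would prolong the route chosen for the first. By Lemma A.1 the type would be unchanged. This contradicts the choice of a longest route. ∎

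**Lemma A.4.** *No track ends in a pair $(c,\tau)$ where $\tau$ is a rewind.*

*Proof.* We exclude a more general situation. Suppose a track ends in $(c,\tau)$, and a $\rho$-route leads from $\tau$ to a rewind whose loop $(\nu,\lambda)$ has rank $\rho$. Suppose that $\lambda$ is an ancestor of the node called by $c$. Choose such a situation with $\rho$ maximal.

No node of rank above $\rho$ lies between $\nu$ and the node called by $c$. Since $K_j=2Z$, the interval $(\nu,\lambda]$ contains a full branch $\nu_0,\dots,\nu_{Z-1}$ of a cell of rank $\rho$. Let $c_i$ be the pending call to $\nu_i$, and let $(c_i,\tau_i)$ be its last occurrence on the track. For $i<Z-1$, the track descends at this pair. By Lemma A.2, the rest of the track is then straight, with $\nu_i^+=\nu_{i+1}$.

Continue this route to the rewind and take the rewind. Then move towards $\nu_0$, taking every further rewind that is met. These rewinds lie over ancestors of $\nu_0$, so by maximality of $\rho$ they have rank at most $\rho$. Since $T$ is finite, we reach a node over $\nu_0$. By Lemma A.1, each $\tau_i$ with $i<Z-1$ thus has a straight route of type $\mu(\nu_i,\nu_{i+1})$ to a node over $\nu_0$.

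The alive leaps with head above $c_0$ are the same at all pairs $(c_i,\tau_i)$. Suppose such a leap has its middle in $(c_A,c_{Z-2}]$. That middle is inside $c_0$, so the head of the leap is the last head of its rank above $c_0$. By Lemma A.3, there are at most $h$ such leaps.

Their middles divide the $(h+1)A$ calls $c_A,\dots,c_{Z-2}$ into at most $h+1$ consecutive groups. One group has at least $A=hR_{j-1}$ calls. Among these, $R_{j-1}$ have the same value of $\mu(\nu_i,\nu_{i+1})$. By Lemma 6.1, two of them form a loop $(c_i,c_d)$. By (1),
$$\mu(\nu_i,\nu_d)=\mu(\nu_i,\nu_{i+1})=\mu(\nu_d,\nu_{d+1}).$$
So (L1)–(L3) hold at $(c_d,\tau_d)$, although the track descends there. This is a contradiction. ∎

### A.3 The simulation

Consider a leap with calls $c_0,\dots,c_d$ to the nodes $\nu_0,\dots,\nu_d$. A *deadline* of this leap is a return $v$ from some $c_i$ with the following property. For some $i'$ with $i<i'\le A$, a return $v'$ from $c_{i'}$ forms a loop $(v',v)$ of $P'$, and
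$$\mu(\nu_i,\nu_{i+1})=\mu(\nu_{i'},\nu_{i'+1}).$$
A path of $P'$ from the middle $c_A$ to a return from $c_0$ contains returns from all of $c_A,\dots,c_0$. By the pigeonhole principle and Lemma 6.1, it contains a deadline.

We say that $v$ *suits* the leap if the middle is an ancestor of $v$ and no deadline is a proper ancestor of $v$.

We build the simulation from *configurations* $(\theta,v,\tilde v)$. Here $\theta$ is a track ending in $(c,\tau)$, and $\tilde v$ is a node of $T'$ that we place over the node $v$ of $P'$. The two nodes have the same point. Either $v=c$ and $\tilde v$ is a call to $\tau$, or they are returns from $c$ and from $\tau$. We start at the roots and maintain two invariants.

- **(I1)** The node $v$ suits every alive leap of $\theta$.
- **(I2)** If a leap is alive on a prefix of $\theta$ that ends at a call $c'$, then either $c'$ suits it or $c'$ is above its middle.

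There are three cases.

**Case 1: $v$ is a call and $\theta$ leaps.** Use the notation of (L1)–(L3), so that $v=c_d$. After the leap, extend the track towards the landing $c_i$, leaping whenever required, and stop on reaching $c_i$. This is possible by Lemma A.4 and the finiteness of $T$. By Lemma A.3, the additional leaps have smaller rank, and their heads are strictly inside $c_0$.

Let the new track end in $(c_i,\tau')$. By Lemma A.1, we have $\mu(\tau,\tau')=\mu(\nu_i,\nu_d)$. The two paths therefore have the same set $\mathrm{Dn}$. So $T'$ has a path from $\tilde v$ to a call to $\tau'$ whose type is that of the loop $(c_i,c_d)$. We make $\tilde v$ a rewind along this path, and continue over $c_i$.

We check (I1). The middles of all new leaps are pending at $c_i$, so $c_i$ suits them. An old leap that stays alive has its head above $c_0$. Its middle is an ancestor of $c_d$ by (I1), and hence of $c_i$ by (L2). So $c_i$ suits it too.

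For (I2), let $c'$ be a call on the new part of the track. It is pending at $c_i$. For a new leap, either the middle is pending at $c'$, so that $c'$ suits the leap, or $c'$ is above the middle. For an old leap that stays alive, $c'$ already occurred on $\theta$ after that leap, so the old (I2) applies.

**Case 2: $v$ is a deadline of an alive leap $W$.** Use the notation from the definition of deadlines, so that $\theta$ ends in $(c_i,\tau)$. Let $\theta'$ be the prefix of $\theta$ that ends at the last occurrence $(c_{i'},\tau')$ of $c_{i'}$ before $W$. Apply Lemma A.2 to the segments before and after $W$. It shows that the route from $\tau'$ to $\tau$ is straight. By Lemma A.1 and (1),
$$\mu(\tau',\tau)=\mu(\nu_{i'},\nu_{i'+1})=\mu(\nu_i,\nu_{i+1})=\mu(\nu_i,\nu_{i'}).$$
The two paths therefore have the same set $\mathrm{Up}$. So $T'$ has a path from $\tilde v$ to a return from $\tau'$ whose type is that of the loop $(v',v)$. We make $\tilde v$ a rewind along this path, and continue with $\theta'$ over $v'$.

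Invariant (I2) passes to prefixes. For (I1), let $W'$ be alive on $\theta'$. By (I2), there are two possibilities.

- The call $c_{i'}$ suits $W'$. The deadlines of $W'$ are then returns from calls $c\sqsubseteq c_{i'}$. No such return lies strictly between $c_{i'}$ and $v'$. So $v'$ suits $W'$.
- The call $c_{i'}$ is above the middle of $W'$. Then the rank of $W'$ is at least that of $W$, so its head is $c_0$ or above $c_0$. By Lemma A.3, it is above $c_0$. Hence $W'$ is alive on $\theta$, and $v$ suits it. Its middle is an ancestor of $v$ and is inside $c_{i'}$, so it precedes $v'$. Since $v'\sqsubseteq v$, the node $v'$ suits $W'$.

**Case 3: otherwise.** We make $\tilde v$ a copy. If $v$ is a call, then $\tau$ is a copy by Lemma A.4. So $v$ and $\tilde v$ have the same symbol and corresponding children. For each child that is a call, we extend the track by a descent.

If $v$ is a return, the last step of $\theta$ is not a leap. Otherwise $v$ would be a return from the head of an alive leap, and by (I1) it would be a deadline of that leap. If $\theta$ has only one pair, both terms continue with $x$, which we copy. In the remaining case the last step is a descent, so the parent of $\tau$ is a copy. Again $v$ and $\tilde v$ have corresponding children. We undo the last descent, and make a new one if the child is a call.

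In this case the points of corresponding children agree by Lemma 5.1. The alive leaps do not change, and $v$ is not a deadline of any of them. So (I1) is preserved, and it gives (I2) for any new pair of the track.

Every case moves to proper descendants in the finite tree $T'$, so the construction terminates. Thus $T'$ simulates $P'$. By induction, the value of $T'$ is at least that of $P'$ on the chosen input. That input was arbitrary, so $P\cdot x\le T\cdot x$. ∎
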